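\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}

\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\theoremstyle{definition}
\newtheorem{rem}[equation]{Remark}
\newtheorem{example}[equation]{Example}
\newtheorem{dfn}[equation]{Definition}
\newtheorem{constr}[equation]{Construction}

\newcommand{\Ch}{\operatorname{Ch}}
\newcommand{\Num}{\operatorname{Num}}
\newcommand{\cd}{\operatorname{cdim}}
\newcommand{\Lie}{\operatorname{Lie}}
\newcommand{\mult}{\operatorname{mult}}
\newcommand{\pr}{\operatorname{pr}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\PS}{\mathbb{P}}
\newcommand{\Gm}{\mathbb{G}_{\mathrm{m}}}
\newcommand{\cT}{\mathcal{T}}

\title{Motives of generic flag varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
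Let $G$ be a quasi-split reductive group, $P$ an arbitrary parabolic
subgroup, $E$ a generic $G$-torsor, and $p$ a prime.
We compute the canonical $p$-dimension of $E/P$ and the complete
decomposition of its Chow motive modulo $p$, by a formula which is uniform
in $G$, $P$, $p$, and the characteristic.
We evaluate the canonical $p$-dimension for the grassmannians of spin
groups and for all exceptional groups.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper is about Chow motives and compressibility of the projective
homogeneous varieties $E/P$, where $E$ is a generic torsor under a
quasi-split reductive group $G$ and $P\subset G$ is a parabolic subgroup.
Every projective homogeneous variety is a specialization of such a variety.
So the generic case gives the best upper bound on canonical $p$-dimension,
and the finest motivic decomposition, valid for all varieties of a given type.

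Two kinds of results are available.
The first concerns a Borel subgroup $P$.
For split $G$, the canonical $p$-dimension was found by Karpenko and
Merkurjev \cite{KM06} and by Zainoulline \cite{Za}, and the motive by Petrov,
Semenov, and Zainoulline \cite{PSZ}.
Versions modulo norms for non-split $G$ are given in \cite{GZ} and \cite{AG}.
The second kind concerns particular families of varieties over whose function
fields the group keeps an anisotropic kernel.
These include the generalized Severi--Brauer varieties \cite{upper}, the
orthogonal \cite{sgog}, unitary \cite{ug}, and quaternionic \cite{KM14}
grassmannians, and the varieties of inner type $E_6$ \cite{GPS}.
Each family has needed its own argument.
The approach through nil-Hecke algebras of \cite{NPSZ} and \cite{CNZ} is
uniform, but it leaves a module to be decomposed.
A basic difficulty is that the Chow ring of $E/P$ is governed by the Chow ring
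of the classifying space $BL$ of a Levi subgroup $L\subset P$, and this ring is
unknown for most $L$.

We show that only a small and explicit quotient of the Chow ring of $BL$
matters, namely its restriction $D$ to the maximal split central torus of $L$.
Our main result, Theorem \ref{main}, expresses the canonical $p$-dimension of
$E/P$ and the multiplicity of every indecomposable summand of its motive
through divided difference operators on such rings $D$.
There is no restriction on $G$, $P$, $p$, or the characteristic.
The operators belong to the {\em relative} root system of the group over the
function field, and they lower degrees by the multiplicities of the roots.
The input consists of the root datum and of the largest powers of $p$ dividing
the dimensions of certain representations.

The main theorem of \cite{ug} on generic hermitian forms, which was our starting
point, becomes the vanishing of one operator (Example \ref{unitary}).
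For spin groups the answer is different, and there are two thresholds
(Theorem \ref{spin}).
Take a generic $n$-dimensional quadratic form with trivial discriminant and
Clifford invariant, let $n-2m\geq13$, and put
$\delta=2^{\lfloor(n-2m-1)/2\rfloor}$.
The grassmannian of totally isotropic $m$-planes is $2$-incompressible exactly
when $n-m\leq\delta$, and its motive is indecomposable exactly when
$n-m\leq\delta/2+1$.
For exceptional groups, Theorem \ref{exceptional} lists the canonical
$p$-dimensions of all generic flag varieties not covered by \cite{Za}.

In Section \ref{central} we determine $D$.
It is a polynomial ring on $p$-primary powers of characters, as follows quickly
from known facts on Severi--Brauer varieties.
Section \ref{classes} contains the key step, Proposition \ref{key}:
a characteristic class which vanishes on the maximal split torus is numerically
trivial modulo $p$ on the variety of minimal parabolic subgroups.
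Ordinary torus localization does not suffice here, because roots can be
divisible by $p$.
We alternate between enlarging the group and localizing with respect to a
subgroup $\mu_p$.

By this proposition, the push-pull operators descend to $D$.
We compute them in Section \ref{operators}.
For a split group they are the operators of Demazure \cite{De}.
Section \ref{multiplicities} reduces the multiplicities of upper motives to
numerical information, and Section \ref{generic} proves the main theorem.
The last two sections contain the explicit computations.

Throughout, $p$ is a fixed prime, $\Ch$ denotes Chow groups modulo $p$, and
motives are Chow motives with coefficients in $\F_p$, see \cite{EKM}.
Equivariant Chow groups are those of \cite{EG1}, and $\Ch(BH)$ is the
$H$-equivariant Chow ring of the point.
Reductive groups are connected.
The canonical $p$-dimension $\cd_pY$ of a smooth projective $F$-variety $Y$ is
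the least dimension of a closed subvariety which has a $0$-cycle of degree prime
to $p$ over $F(Y)$.
The variety is {\em $p$-incompressible} if $\cd_pY=\dim Y$.

\section{Restriction to a central torus}
\label{central}

Let $L$ be a reductive group over a field and let $S\subset L$ be a central split
torus with character lattice $\Lambda$.
The ring $\Ch(BS)$ is the symmetric algebra of $\Lambda/p\Lambda$, which we denote
by $\F_p[\Lambda]$.
We write $f|_S$ for the restriction of $f\in\Ch(BL)$ and
$$
D(L)\subset\F_p[\Lambda]
$$
for the ring of all such restrictions.
For $\chi\in\Lambda$, let $\delta(\chi)$ be the largest power of $p$ dividing the
dimension of every representation of $L$ on which $S$ acts by $\chi$.

\begin{prop}
\label{D}
One has $\chi^{\delta(\chi)}\in D(L)$ for every $\chi\in\Lambda$.
If $\chi_1,\dots,\chi_s$ is a basis of $\Lambda$ with minimal
$\sum\delta(\chi_i)$, then
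$$
D(L)=\F_p\big[\chi_1^{\delta(\chi_1)},\dots,\chi_s^{\delta(\chi_s)}\big].
$$
\end{prop}

\begin{proof}
Put $\delta=\delta(\chi)$ and take a representation $V$ of weight $\chi$ with
$(\dim V)/\delta$ prime to $p$.
Then $c_\delta(V)|_S=\binom{\dim V}{\delta}\chi^\delta$, and the binomial
coefficient is prime to $p$.
This proves the first statement.

A generic $L/S$-torsor gives a homomorphism $\chi\mapsto A_\chi$ from $\Lambda$ to
the Brauer group of its field of definition.
The index of $A_\chi$ is the greatest common divisor of the dimensions of the
representations of weight $\chi$, see \cite[Theorem 4.4 and Remark 4.5]{KM08} and
\cite[Theorem 6.1]{Me}.
So its $p$-part is $\delta(\chi)$.

Let $f\in\Ch(BL)$ be homogeneous.
Choose representations $V_i$ of weights $\chi_i$ with $\dim V_i>\deg f$.
Since $\prod(V_i\setminus0)\to\prod\PS(V_i)$ is an $S$-torsor, $f$ gives an
$L/S$-equivariant class on $\prod\PS(V_i)$.
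Twisting by the generic torsor, we get a class on a product of Severi--Brauer
varieties $Z_i$ of the classes $A_{\chi_i}$.
Over an algebraic closure, this class is the polynomial $f|_S$ with each $\chi_i$
replaced, up to sign, by the hyperplane class $h_i$.

Suppose that a monomial of $f|_S$ contains $\chi_i$ with exponent $a$.
Pass to the function field of $\prod_{j\neq i}Z_j$.
These factors become projective spaces, so that $h_i^a$ is rational on $Z_i$.
By the index reduction formula \cite{SvdB}, the $p$-part of the index of
$A_{\chi_i}$ over this field is the minimum of the numbers
$\delta(\chi_i+\sum_{j\neq i}a_j\chi_j)$, $a_j\in\Z$.
By the choice of the basis, this minimum is $\delta(\chi_i)$.
Finally, on a Severi--Brauer variety, $h^a\neq0$ is rational modulo $p$ only if
the $p$-part of the index divides $a$,
see \cite[Corollary 1.3.2 and Proposition 2.1.1]{K95}.
So $\delta(\chi_i)$ divides $a$.
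\end{proof}

\section{Varieties of minimal parabolic subgroups}
\label{classes}

A field is {\em $p$-special} if all its finite extensions have $p$-primary degree.
Every field has a {\em $p$-special closure}: a $p$-special algebraic extension
whose finite subextensions have degree prime to $p$.
In this section and the next one we work over a $p$-special field $K$.

For a smooth projective variety $Z$, let $\Num(Z)$ be $\Ch(Z)$ modulo the kernel of
the pairing $\deg(ab)\in\F_p$.
If $Z(K)=\emptyset$, then $\Num(Z)=0$.
By adjunction, correspondences preserve numerical triviality.

We need the following well-known form of the localization formula
(for its use modulo $p$, see \cite{Ha}).
If $\mu=\mu_p$ acts trivially on $Z$, then $\Ch_\mu(Z)=\Ch(Z)[t]$.

\begin{lemma}
\label{loc}
Let $\mu=\mu_p$ act on a smooth projective variety $X$.
For $a\in\Ch_\mu(X)$ one has
$$
a=\sum_Z(i_Z)_*\big(a|_Z/e(N_Z)\big)\quad\text{in }\Ch_\mu(X)[t^{-1}],
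$$
where $i_Z:Z\hookrightarrow X$ runs over the components of the fixed locus and
$e(N_Z)$ is the top equivariant Chern class of the normal bundle.
\end{lemma}

\begin{proof}
The fixed locus is smooth and the weights of $N_Z$ are non-zero.
So $e(N_Z)$ is invertible in $\Ch(Z)[t^{\pm1}]$.
On the complement of the fixed locus the action is free, so that the equivariant
Chow groups of the complement vanish in large codimension.
Hence $t^Na=\sum(i_Z)_*b_Z$ for some $N$ and some $b_Z$.
Restriction to $Z$ gives $t^Na|_Z=e(N_Z)b_Z$.
\end{proof}

Let $H$ be a reductive $K$-group, $S$ a maximal split torus with character lattice
$\Lambda$, and $M$ the centralizer of $S$.
Let $Q$ be a minimal parabolic subgroup with Levi subgroup $M$, and put $X=H/Q$.
We use the structure theory of \cite{BT}.
Let $\Phi\subset\Lambda$ be the relative root system and $W$ its Weyl group.
We take the weights of $S$ on $\Lie H/\Lie Q$ as positive roots.
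We identify
$$
\Ch(BM)=\Ch(BQ)=\Ch_H(X)
$$
and write $c:\Ch(BM)\to\Ch(X)$ for the forgetful homomorphism.

\begin{lemma}
\label{fixed}
Let $\mu\subset S$ be a closed subgroup and let $H_1$ be the identity component of
its centralizer.
A component $Z$ of $X^\mu$ with $Z(K)\neq\emptyset$ contains a point $nQ$, where
$n\in H(K)$ normalizes $S$.
Moreover, $Z=H_1/Q_1$, where $Q_1=H_1\cap nQn^{-1}$ is a minimal parabolic subgroup
of the reductive group $H_1$ with Levi subgroup $M$.
\end{lemma}

\begin{proof}
The scheme $X^\mu$ is smooth and $H_1$ is reductive, see \cite[A.8.10, A.8.12]{CGP}.
By the fixed point theorem for split tori, $Z$ has an $S$-fixed $K$-point.
Its stabilizer is a minimal parabolic subgroup containing $S$, so the point has the
form $nQ$.
The group $nQn^{-1}$ is the parabolic subgroup of $H$ attached to a cocharacter of $S$.
The same cocharacter defines $Q_1$ in $H_1$.
The closed imbedding $H_1/Q_1\to Z$ is bijective on tangent spaces, because taking
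$\mu$-invariants is exact.
So it is an isomorphism.
\end{proof}

In particular, the components of $X^S$ which have a $K$-point are isolated points,
indexed by $W$.

\begin{constr}
\label{enlarge}
Let $\alpha$ be a simple root.
The simple roots form a basis of the character lattice of the image of $S$ in the
adjoint group.
So this image has a cocharacter $\lambda$ with $\langle\alpha,\lambda\rangle=1$.
Let $\Gm$ act on $H$ through $\lambda$ and put
$$
\tilde H=H\rtimes\Gm,\quad \tilde Q=Q\rtimes\Gm,\quad
\tilde M=M\times\Gm,\quad \tilde S=S\times\Gm.
$$
These groups satisfy the same assumptions as $H,Q,M,S$, and $\tilde H/\tilde Q=X$.
The character lattice of $\tilde S$ is $\tilde\Lambda=\Lambda\oplus\Z t$, and $\alpha$
becomes the root $\tilde\alpha=\alpha+t$.
In particular, the subgroup $\mu_p\subset\Gm$ acts non-trivially on $X$.
We extend $f\in\Ch(BM)$ to $\tilde M$ by pull-back along the projection.
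This does not change $c(f)$, and $f|_{\tilde S}$ is the polynomial $f|_S$.
\end{constr}

Let $\cT$ be an $S$-torsor over a smooth projective variety $A$.
For a smooth projective $S$-variety $Z$, we put $Z_\cT=(\cT\times Z)/S$.
This is a Zariski locally trivial fibration over $A$ with fiber $Z$.
An $S$-equivariant class $f$ on $Z$ gives a class $f_\cT\in\Ch(Z_\cT)$.

\begin{prop}
\label{key}
Let $f\in\Ch(BM)$ satisfy $f|_S=0$.
Then $f_\cT$ vanishes in $\Num(X_\cT)$ for every $\cT$.
In particular, $c(f)$ vanishes in $\Num(X)$, and the $S$-equivariant push-forward
of $f$ from $X$ to the point vanishes in $\F_p[\Lambda]$.
\end{prop}

\begin{proof}
The last two statements are obtained by taking for $A$ a point and a product of large
projective spaces, respectively.
We prove the first one by induction on $\dim X$, for all $H$ and $\cT$ at once.
If $X$ is a point, then $f_\cT$ is the image of $f|_S=0$.

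Let $\dim X>0$.
Apply Construction \ref{enlarge} and replace $\cT$ by $\cT\times\Gm$.
This changes neither $X_\cT$ nor $f_\cT$.
So we may assume that there are subgroups $\mu=\mu_p\subset\Gm\subset S$ with $\mu$
acting non-trivially on $X$.
They act on the fibers of $X_\cT\to A$.
The multiplication $S\times\mu\to H$ provides a $\mu$-equivariant lift $\hat f$ of $f_\cT$.
Every $g\in\Ch(X_\cT)$ also has a $\mu$-equivariant lift $\hat g$, because the forgetful
map $\Ch_{\Gm}\to\Ch$ is surjective.

The $\mu$-fixed locus of $X_\cT$ is the union of the $Z_\cT$, with $Z$ a component of $X^\mu$.
Apply Lemma \ref{loc} to $\hat f\hat g$ and push forward to the point.
We see that $\deg(f_\cT g)=0$, provided that for every $Z$ all coefficients of
$$
\hat f|_{Z_\cT}\in\Ch(Z_\cT)[t]
$$
are numerically trivial.
If $Z(K)=\emptyset$, this holds because $Z_\cT(K)=\emptyset$.

Otherwise $Z=H_1/Q_1$ as in Lemma \ref{fixed}, and $\dim Z<\dim X$.
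The restriction $f'\in\Ch_{H_1}(Z)=\Ch(BM)$ of $f$ is the conjugate of $f$ by $n$.
So $f'|_S=0$.
The pull-back of $f'$ along the multiplication $H_1\times\mu\to H_1$ is a polynomial
$\sum f_jt^j\in\Ch(BM)[t]$, and $\hat f|_{Z_\cT}=\sum(f_j)_\cT t^j$.
Since the multiplication maps $S\times\mu$ to $S$, we have $\sum(f_j|_S)t^j=0$.
Thus the induction hypothesis applies to every $f_j$.
\end{proof}

\section{Relative Demazure operators}
\label{operators}

We keep the notation of Section \ref{classes}.
Let $Q'\supset Q$ be a parabolic subgroup, $M'\supset M$ its Levi subgroup, and
$W'\subset W$ the relative Weyl group of $M'$.
The projection $\pi:H/Q\to H/Q'$ gives the operator
$$
\partial_{Q'}=\pi^*\pi_*\quad\text{on }\Ch_H(X)=\Ch(BM).
$$
The polynomial $(\partial_{Q'}f)|_S$ is the $S$-equivariant push-forward of $f$ from the
fiber $Q'/Q=M'/(Q\cap M')$.
By Proposition \ref{key} applied to $M'$, it depends only on $f|_S$.
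Therefore $\partial_{Q'}$ acts on $D(M)$.

Let $m_\alpha$ be the multiplicity of $\alpha\in\Lambda$ in $\Lie H$.
A simple root $\alpha$ gives a reflection $s_\alpha\in W$ and a parabolic subgroup
$Q_\alpha\supset Q$.
We put
$$
\partial_\alpha=\partial_{Q_\alpha},\qquad
d_\alpha=\dim Q_\alpha/Q=m_\alpha+m_{2\alpha}.
$$
We write $s_\alpha\chi=\chi-\langle\chi,\alpha^\vee\rangle\alpha$.
The number $\langle\chi,\alpha^\vee\rangle$ is an integer, since $\tilde\alpha$ is
primitive in $\tilde\Lambda$.
Let $u_\alpha\in\F_p^\times$ be $2^{-m_{2\alpha}}$ for odd $p$ and $1$ for $p=2$.

\begin{prop}
\label{formula}
Let $\alpha$ be a simple root.
\begin{enumerate}
\item[(a)]
For $f,g\in D(M)$ one has
$\partial_\alpha(fg)=\partial_\alpha(f)g+s_\alpha(f)\partial_\alpha(g)$.
\item[(b)]
Let $\chi^\delta\in D(M)$, where $\chi\in\Lambda$ and $\delta$ is a power of $p$.
If $p$ divides $\langle\chi,\alpha^\vee\rangle$, then $\partial_\alpha(\chi^\delta)=0$.
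Otherwise $\delta\geq d_\alpha$ and
$$
\partial_\alpha(\chi^\delta)=u_\alpha\langle\chi,\alpha^\vee\rangle\,\alpha^{\delta-d_\alpha}.
$$
\item[(c)]
If $p=2$ and $2\alpha\in\Phi$, then $\partial_\alpha=0$.
\end{enumerate}
\end{prop}

By Proposition \ref{D}, the rules (a) and (b) determine $\partial_\alpha$.

\begin{proof}
Replacing $H$ by the Levi subgroup of $Q_\alpha$, we may assume that $\alpha$ is the only
simple root.
Apply Construction \ref{enlarge}, and write $\partial$ and $s$ for the operator and the
reflection of $\tilde H$.
Those of $H$ are obtained by putting $t=0$.
We use Lemma \ref{loc} for $\mu=\mu_p\subset\Gm$ acting on $X_\cT$, where $\cT$ is the standard
$S$-torsor over a product $A$ of projective spaces, and we push forward to $A$.
As $A$ grows, the rings $\Ch(A)[t]$ approximate $\F_p[\tilde\Lambda]$.

Assume first that $p$ is odd or $2\alpha\notin\Phi$.
Then no root is trivial on $\mu$.
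By Lemma \ref{fixed}, only two components of $X^\mu$ have $K$-points, and they are the two
points indexed by $W$.
The other components do not contribute, since $\Ch(A)=\Num(A)$.
We get
$$
\partial f=f/e+s(f)/s(e),\quad\text{where }e=u_\alpha^{-1}\tilde\alpha^{d_\alpha}.
$$
As $\partial1=0$, we have $s(e)=-e$, so that $\partial f=(f-sf)/e$.
This gives (a).
It also gives
$\partial(\chi^\delta)=u_\alpha\langle\chi,\alpha^\vee\rangle\tilde\alpha^{\delta-d_\alpha}$.
This element is a polynomial, and (b) follows.

Assume now that $p=2$ and $2\alpha\in\Phi$.
The group $H_1\subset\tilde H$ of Lemma \ref{fixed} has the roots $\pm2\tilde\alpha$.
So $Z=H_1/Q_1$ contains both $\tilde S$-fixed $K$-points, and it is the only component of
$X^\mu$ with a $K$-point.
The first case applies to $H_1$.
Let $\partial'$ be its operator on $D(\tilde M)$.
We have $s\chi-\chi\in\Z\cdot2\tilde\alpha$.
Hence $\langle\chi,\alpha^\vee\rangle$ is always even, and $\partial'$ is a derivation by (a).
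Since $2\tilde\alpha$ vanishes modulo $2$, (b) shows that $\partial'(\chi^\delta)\in\F_2$.

The class $e(N_Z)$ is $H_1$-equivariant and restricts to $e=\tilde\alpha^{m_\alpha}$ on $\tilde S$.
For a large power $q$ of $2$, one has $e(N_Z)^q=t^{qm_\alpha}=e^q$ in $\Ch(Z_\cT)[t]$.
So Lemma \ref{loc} gives $e^q\partial f=\partial'(fe^{q-1})$ in $\Ch(A)[t^{\pm1}]$.
After cancellation of $e^{q-2}$, we get
$$
e^2\partial f=e\,\partial'f+f\,\partial'e\quad\text{in }\F_2[\tilde\Lambda].
$$
The case $f=1$ shows that $\partial'e=0$.
Thus $e\,\partial f=\partial'f$.
For $f=\chi^\delta$ the right side is a constant and $e$ is not, so both sides vanish.
Such elements generate $D(M)$.
Hence $\partial'$ and $\partial$ vanish on $D(M)$.
This proves (c), and with it (a) and (b).
\end{proof}

\begin{lemma}
\label{sum}
Assume that no relative root of $M'$ lies in $p\Lambda$.
Let $e=\prod\alpha^{m_\alpha}$, the product being over the positive relative roots of $M'$.
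Then $\partial_{Q'}f=\sum_{w\in W'}w(f/e)$ for $f\in D(M)$.
\end{lemma}

\begin{proof}
Lift $f$ to an integral class and apply the Bott residue formula \cite{EG2} to the action
of $S$ on $Q'/Q$.
The contribution of each fixed component lies in the integral symmetric algebra of $\Lambda$
with the roots of $M'$ inverted.
If the component has no $K$-point, its contribution is divisible by $p$ in this ring.
Now reduce modulo $p$ and use Lemma \ref{fixed}.
\end{proof}

By a {\em word} we mean a composition $\partial_{\alpha_1}\cdots\partial_{\alpha_l}$,
where $l\geq0$ and the $\alpha_i$ are simple roots.

\begin{prop}
\label{words}
\begin{enumerate}
\item[(a)]
For $f\in\Ch(BM)$, the class $c(f)$ vanishes in $\Num(X)$ if and only if every word sends
$f|_S$ to a polynomial without constant term.
\item[(b)]
The operator $\partial_{Q'}$ is the word given by any reduced decomposition of the longest
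element of $W'$.
\item[(c)]
The pull-back $\pi^*:\Num(H/Q')\to\Num(X)$ is injective.
\end{enumerate}
\end{prop}

\begin{proof}
Consider the Bott--Samelson variety
$$
Q_{\alpha_1}\times^Q\dots\times^QQ_{\alpha_l}/Q\longrightarrow X.
$$
It is a tower of fibrations with fibers $Q_{\alpha_i}/Q$.
The $Q$-equivariant push-forward of $f$ from this tower to the point is
$\partial_{\alpha_1}\cdots\partial_{\alpha_l}f$.
If $w=s_{\alpha_1}\cdots s_{\alpha_l}$ is a reduced decomposition, the tower maps birationally
onto the closure of the relative Bruhat cell $QwQ/Q$, see \cite{BT}.
For the longest element of $W'$ this closure is $Q'/Q$, which proves (b).

For (a), it remains to see that the closures of these cells span $\Num(X)$.
Take the Bia{\l}ynicki-Birula decomposition of $X$ for a general cocharacter of $S$ defining $Q$.
By \cite[\S3]{Br}, the closures of the graphs of its affine bundles give correspondences which
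identify $\Ch(X)$ with the sum of the $\Ch(Z)$ over the components $Z$ of $X^S$.
The components without $K$-points give numerically trivial classes.
The remaining components are the points $w\in W$, and they give the closures of the cells.

Finally, $\pi$ is Zariski locally trivial and its fiber has a $K$-point.
So $\pi_*$ is surjective on Chow groups, and (c) follows from the projection formula.
\end{proof}

\section{Multiplicities of upper motives}
\label{multiplicities}

Let $H$ be a reductive group over a field $F$ which becomes of inner type over a Galois extension
of $p$-primary degree.
Let $Y$ be a variety of parabolic subgroups of $H$.
Let $X$ be a variety of parabolic subgroups of $H_{F'}$, where $F'/F$ is a finite separable
extension.
We regard $X$ as an $F$-variety.

The multiplicity of a correspondence on $X$ is its degree over the first factor.
It defines a ring homomorphism $\mult$ from the endomorphisms of the motive $M(X)$ to $\F_p$.
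The {\em upper motive} $U(X)$ is the indecomposable summand of $M(X)$ whose projector has
multiplicity $1$.
We use the following results of Karpenko.
\begin{enumerate}
\item[(U1)]
The Krull--Schmidt principle holds for these motives.
Every indecomposable summand of $M(Y)$ is a shift of $U(X)$ for some $X$ as above,
see \cite[Theorem 1.1, Corollary 2.2]{outer}.
\item[(U2)]
Two such varieties have isomorphic upper motives if and only if each has a $0$-cycle of degree
prime to $p$ over the function field of the other, see \cite[Corollary 2.15]{upper}.
\item[(U3)]
Let $d$ be the largest shift of a Tate summand of $U(Y)$ over an algebraic closure.
Then $\cd_pY=d$, and the dual of $U(Y)$ is $U(Y)(-d)$,
see \cite[Theorem 5.1, Proposition 5.2]{icm}.
\end{enumerate}

The next lemma is a form of the usual generic point argument; compare the method of shells in
\cite{GPS}.

\begin{lemma}
\label{mult}
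Assume that the type of $X$ refines that of $Y$, so that there is a projection $\pi:X\to Y$.
Let $K$ be a $p$-special closure of $F(X)$.
Then the number of summands $U(X)(i)$ in the complete decomposition of $M(Y)$ is the dimension of
the image of $\pi_*\Ch(X)\cap\Ch^i(Y)$ in $\Num^i(Y_K)$.
\end{lemma}

\begin{proof}
The endomorphism ring of $U(X)$ is local, with residue homomorphism $\mult$.
So the number in question is the rank of the pairing
$$
(a,b)\mapsto\mult(b\circ a),\qquad a:U(X)(i)\to M(Y),\quad b:M(Y)\to U(X)(i).
$$
The rank does not change if $U(X)$ is replaced by $M(X)$, because the projector has multiplicity $1$.
We then have
$$
\mult(b\circ a)=\deg\big(a_\eta\cdot(\pr_*b)_{F(X)}\big).
$$
Here $a_\eta\in\Ch_i(Y_{F(X)})$ is the generic fiber of $a$, and $\pr:Y\times X\to Y$ is the projection.
Every element of $\Ch_i(Y_{F(X)})$ has the form $a_\eta$.
By a transfer argument, numerical triviality over $F(X)$ is equivalent to numerical triviality over $K$.

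It remains to prove that $\pr_*\Ch(Y\times X)=\pi_*\Ch(X)$.
The graph of $\pi$ gives one inclusion.
Let $Z\subset Y\times X$ be an integral closed subvariety.
Over $F(Z)$ the group has a parabolic subgroup of the type of $X$.
By conjugacy of minimal parabolic subgroups, every $F(Z)$-point of $Y$ lifts to $X$.
So the projection $Z\to Y$ factors rationally through $\pi$.
The closure of the graph of this factorization shows that $\pr_*[Z]\in\pi_*\Ch(X)$.
\end{proof}

\section{Generic flag varieties}
\label{generic}

Let $G$ be a quasi-split reductive group over a field $k$.
Take a representation of $G$ with a dense open subset $V_0$ such that there is a $G$-torsor
$V_0\to V_0/G$.
Its generic fiber $E$, defined over $F=k(V_0/G)$, is a {\em generic torsor}.
We write $G_E$ for the twist of $G$ by $E$.
From now on $k$ is $p$-special.
Replacing an arbitrary base field by its $p$-special closure does not change canonical $p$-dimensions.

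Fix a Borel subgroup of $G$ and a maximal torus in it.
All parabolic and Levi subgroups of $G$ below are standard.
Let $P$ be a parabolic subgroup, $L$ its Levi subgroup, and $S$ the maximal split central torus of $L$.
Put $X=E/P$, and let $K$ be a $p$-special closure of $F(X)$.
Note that $k$ is algebraically closed in $K$.
The generic point of $X$ reduces $E_K$ to $P$, and therefore to $L$.
Twisting $G\supset P\supset L$ by the resulting $L$-torsor gives $K$-groups $H\supset Q\supset M$ with
$X_K=H/Q$.
The maximal split central torus of $M$ is $S_K$.

\begin{dfn}
The subgroup $P$ is {\em admissible} if $Q$ is a minimal parabolic subgroup of $H$.
\end{dfn}

Every parabolic subgroup $P'$ has an {\em associated} admissible subgroup $P\subset P'$.
Its type is that of the minimal parabolic subgroups of $G_E$ over a $p$-special closure $K'$ of $F(E/P')$.
This $P$ is admissible because $(E/P)_{K'}$ is a rational variety, so that no flag variety acquires a
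$0$-cycle of degree prime to $p$ on passing from $K'$ to $K'(E/P)$.
By (U2), $U(E/P')\simeq U(E/P)$.

Let $P$ be admissible and put $D=D(L)$.
Twisting does not change quotient stacks, and hence does not change equivariant Chow groups.
So there is a homomorphism $\Ch_G(G/P)\to\Ch_H(H/Q)$.
It commutes with restriction to $S$ and with the push-pull operators.
Therefore $D$ is a subring of $D(M)$, stable under the operators of Section \ref{operators}.
We denote them by $\partial_\alpha$ and $\partial_{P'}$, where $P'\supset P$.
The roots and their multiplicities are those of $S$ on $\Lie G$.
Thus $D$ and the operators are given explicitly by Propositions \ref{D}, \ref{formula}, and \ref{words}(b).

\begin{dfn}
Let $J\subset D$ be the set of polynomials which every word sends to a polynomial without constant term.
We put $R(P)=D/J$.
\end{dfn}

\begin{prop}
\label{R}
For admissible $P$, the set $J$ is a homogeneous ideal, and $R(P)$ is the image of $\Ch(X)$ in $\Num(X_K)$.
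\end{prop}

\begin{proof}
The homomorphism $\Ch(BL)=\Ch_G(G/P)\to\Ch(X)$ is surjective, by homotopy invariance and localization.
Now apply Proposition \ref{words}(a).
\end{proof}

If $G$ is not split, motives induced from finite extensions also occur.
An {\em admissible pair} $(l,P)$ consists of a finite separable extension $l/k$ and an admissible subgroup
$P\subset G_l$.
Let $U(l,P)$ be the upper motive of the $F$-variety $E_l/P$, where $E_l=E\otimes_kl$.
By (U2), two pairs give isomorphic motives if and only if they are isomorphic over $k$.
Let $\Gamma$ be the group of automorphisms of $l/k$ preserving $P$.
It acts on the character lattice of $S$, and so on $D$.

\begin{thm}
\label{main}
Let $P'\subset G$ be any parabolic subgroup and let $Y=E/P'$.
\begin{enumerate}
\item[(a)]
Every indecomposable summand of $M(Y)$ is a shift of $U(l,P)$ for an admissible pair with $P\subset P'_l$.
For split $G$, only $l=k$ occurs.
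The number of summands $U(l,P)(i)$ is the dimension of the degree $i$ component of the image of
$$
D\to R(P),\qquad f\mapsto\partial_{P'}\Big(\sum_{g\in\Gamma}gf\Big).
$$
\item[(b)]
If $P$ is the admissible subgroup associated with $P'$, then
$$
\cd_pY=\dim G/P-\max\{i\;|\;R(P)^i\neq0\}.
$$
\end{enumerate}
\end{thm}

\begin{proof}
By (U1) and (U2), every summand is a shift of some $U(l,P)$.
More precisely, by \cite[Theorem 1.1]{outer}, $l$ can be taken inside the minimal extension over which $G$
becomes of inner type.
Put $X=E_l/P$ and let $K$ be a $p$-special closure of its function field.
If a shift of $U(X)$ occurs in $M(Y)$, then $M(Y_K)$ has a Tate summand.
So $Y(K)\neq\emptyset$, and $P\subset P'_l$ by admissibility.

We apply Lemma \ref{mult} to $\pi:X\to Y$.
Let $\pi':X\to Y_l$ be the projection over $l$.
The scheme $X\otimes_kl$ is the disjoint union of the varieties $E_l/g(P)$, for the automorphisms $g$ of $l/k$,
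and of varieties defined over proper extensions of $l$.
The latter have no $K$-points.
The variety $E_l/g(P)$ has a $K$-point only if $g(P)\supset P$, that is, only if $g\in\Gamma$.
Therefore, for $a\in\Ch(X)$, the classes
$$
\pi_*a\quad\text{and}\quad\pi'_*\sum_{g\in\Gamma}ga
$$
have the same image in $\Num(Y_K)$.
By Proposition \ref{words}(c), the pull-back along $\pi'$ is injective on $\Num(Y_K)$.
Now (a) follows from Proposition \ref{R} applied to $G_l$.

For (b), (U2) and (U3) allow us to assume that $P'=P$.
By (a), the motive $U(Y)(i)$ is a summand of $M(Y)$ if and only if $R(P)^i\neq0$.
By Poincar\'e duality and (U3), the set of these $i$ is stable under $i\mapsto\dim Y-\cd_pY-i$.
Its smallest element is $0$.
So its largest element is $\dim Y-\cd_pY$.
\end{proof}

\begin{rem}
The operators also determine which subgroups are admissible.
The Borel subgroup is admissible.
A larger subgroup $P'$ is admissible if and only if $1\notin\partial_{P'}(D)$ for every admissible
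$P\subsetneq P'$.
Indeed, $1\in\partial_{P'}(D)$ means that the generic fiber of $E/P\to E/P'$ has a $0$-cycle of degree prime to $p$.
\end{rem}

\begin{rem}
Every $G$-torsor $E'$ over an infinite extension of $k$ is a specialization of the generic torsor.
Projectors specialize to projectors, see \cite[\S20.3]{Fu} and \cite[\S9]{ug}.
So the decomposition of Theorem \ref{main}(a) gives a decomposition of $M(E'/P')$, which need not be complete.
By (U3), the number in Theorem \ref{main}(b) is the maximum of $\cd_p(E'/P')$ over all $E'$.
\end{rem}

Two observations will be used in the computations.
First, $J$ is stable under all $\partial_\alpha$.
Second, let $I\subset D$ be an ideal with homogeneous generators of positive degree which all $\partial_\alpha$
map into $I$.
Then $I\subset J$ by Proposition \ref{formula}(a).

\section{Unitary and spin grassmannians}
\label{classical}

In this section $p=2$.
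We write $X_m$ for the grassmannian of totally isotropic $m$-planes of a generic form, and $P_m$ for the
stabilizer of a flag of totally isotropic subspaces of dimensions $1,\dots,m$.
The torus $S$ of $P_m$ acts on the successive quotients of the flag by characters $x_1,\dots,x_m$.
For $i<m$ the $i$th simple root is $x_i-x_{i+1}$.
We abbreviate $\partial_{\alpha_i}$ to $\partial_i$.

\begin{example}
\label{unitary}
Let $G$ be a non-split quasi-split unitary group in $n$ variables.
The admissible subgroups are the $P_m$ with $m\leq n/2$.
For each $m\geq1$, the last operator $\partial_m$ vanishes.
For $n>2m$ this is Proposition \ref{formula}(c).
For $n=2m$ we have $D=\F_2[x_1^2,\dots,x_m^2]$, and the last root is $2x_m$, of multiplicity $1$.
So Proposition \ref{formula}(b) applies.

Let $X_m=E/P'$.
On the ring $D$ of $P_{m'}$ with $m'>m$, the word $\partial_{P'}$ involves $\partial_{m'}$ and is therefore zero.
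On the ring $D$ of $P_m$, the image of $\partial_{P'}$ is killed by all $\partial_i$, so its image in $R(P_m)$ lies
in degree $0$.
Thus $U(X_m)$ is the only summand of $M(X_m)$ which is not induced from the quadratic extension.
Moreover, the Bott--Samelson varieties of the non-zero words map into a fiber of $E/P_m\to X_m$.
So $R(P_m)$ vanishes in degrees above $\dim P'/P_m$, and $X_m$ is $2$-incompressible.
This recovers \cite[Theorem 8.1]{ug}.
\end{example}

Now let $\operatorname{char}k\neq2$ and let $G$ be the split even Clifford group in dimension $n$.
The torsor $E$ gives a generic quadratic form with trivial discriminant and Clifford invariant.
Up to a purely transcendental extension, this is also the form given by a generic $\operatorname{Spin}_n$-torsor.

Forms with trivial invariants are split in dimension $\leq6$ and isotropic in dimension $10$.
Anisotropic ones exist in all other dimensions: use \cite[\S82]{EKM}, subforms of codimension $1$, and, in dimension
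$9$, a $3$-fold Pfister form with a variable added.
The generic form specializes to all of them.
By Springer's theorem, the admissible subgroups are therefore the Borel subgroup and the $P_m$ with $n-2m\geq7$,
$n-2m\neq10$.
For $n-2m=10$, the variety $X_m$ has the same upper motive as $X_{m+1}$.
For $n-2m\leq6$, its canonical $2$-dimension is computed in \cite{KM06}.
The next theorem covers all other cases.

\begin{thm}
\label{spin}
Let $m\geq1$ and $r=n-2m\geq7$, $r\neq10$.
Put $\delta=2^{\lfloor(r-1)/2\rfloor}$, and let $N$ be the smallest power of $2$ with $N\geq\max(\delta,n-m)$.
\begin{enumerate}
\item[(a)]
One has $\cd_2X_m=\dim X_m-(N-\delta)$.
In particular, $X_m$ is $2$-incompressible if and only if $n-m\leq\delta$.
\item[(b)]
The shifts of $U(X_m)$ occurring in $M(X_m)$ are $0,\delta,2\delta,\dots,N-\delta$, each with multiplicity $1$.
\item[(c)]
If $r\geq13$, then $M(X_m)$ is indecomposable if and only if $n-m\leq\delta/2+1$.
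\end{enumerate}
\end{thm}

\begin{proof}
The Levi subgroup of $P_m$ is the product of $\Gm^m$ and the even Clifford group in dimension $r$.
The lattice $\Lambda$ has a basis $x_1,\dots,x_m,h$ such that the weights of $S$ on the spinors are
$h-\sum_{i\in I}x_i$, $I\subset\{1,\dots,m\}$.
We have $\delta(x_i)=1$.
If the coefficient of $h$ in $\chi$ is odd, then $\delta(\chi)=\delta$.
Indeed, the representations of $\operatorname{Spin}_r$ on which the kernel of the vector representation acts by
$-1$ have dimension divisible by $\delta$, and a (half-)spin representation has dimension $\delta$.
So
$$
D=\F_2[x_1,\dots,x_m,z],\quad\text{where }z=h^\delta.
$$
The root system has type $B_m$.
For $i<m$, the operator $\partial_i$ is the usual divided difference in $x_i,x_{i+1}$, and it is $\F_2[z]$-linear.
The last simple root is $x_m$, of multiplicity $r$.
Its operator is linear over $\F_2[x_1,\dots,x_m]$.
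For $z_j=z^{2^j}$ we have
$$
\partial_mz_j=x_m^{e_j},\quad\text{where }e_j=2^j\delta-r.
$$

The symmetric polynomials of positive degree in $x_1,\dots,x_m$ are killed by all the operators.
So they lie in $J$, and hence $x_m^m\in J$.
Write $N=2^a\delta$.
Then $e_a\geq m$, and so $z_a\in J$.
It follows that $R(P_m)$ vanishes in degrees above $\binom m2+N-\delta$.

We claim that $z_0\cdots z_{a-1}\notin J$.
For $j<a$ one has $0\leq e_j\leq m-1$, so we can put
$$
T_j=\partial_{m-e_j}\cdots\partial_{m-1}\partial_m.
$$
The products of distinct $z_i$ form a basis of $D$ over $\F_2[x_1,\dots,x_m]$.
Filter $D$ by the number of factors.
Each $T_j$ lowers this filtration.
Modulo terms with fewer than $j$ factors,
$$
\partial_m(z_0\cdots z_j)\equiv\sum_{i\leq j}x_m^{e_i}\,z_0\cdots\widehat{z_i}\cdots z_j.
$$
The operator $\partial_{m-e_j}\cdots\partial_{m-1}$ sends $x_m^{e_j}$ to $1$ and kills the lower powers of $x_m$.
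So $T_j(z_0\cdots z_j)\equiv z_0\cdots z_{j-1}$ modulo such terms.
Consequently $T_0\cdots T_{a-1}(z_0\cdots z_{a-1})=1$, as claimed.

Let $X_m=E/P'$ and $\rho=x_1^{m-1}x_2^{m-2}\cdots x_{m-1}$.
Then $\partial_{P'}(\rho z^i)=z^i$.
So the top degree of $R(P_m)$ is exactly $\binom m2+N-\delta$.
Moreover, $\partial_{P'}(D)$ consists of polynomials symmetric in the $x_i$, so its image in $R(P_m)$ is
$\F_2[z]/(z^{2^a})$.
Since $\dim P'/P_m=\binom m2$, Theorem \ref{main} gives (a) and (b).

We turn to (c).
Suppose that $n-m\geq\delta/2+2$.
The subgroup $P_{m+1}$ is admissible, and in its ring $D$ one has
$$
\partial_{P'}(\rho h^{\delta/2})=x_{m+1}^e,\quad\text{where }0<e=\delta/2-r+2\leq m.
$$
The word $\partial_{m+1-e}\cdots\partial_m$ sends this element to $1$.
So $U(X_{m+1})(e)$ is a summand of $M(X_m)$, and $M(X_m)$ is decomposable.

Suppose now that $n-m\leq\delta/2+1$.
By (b), $U(X_m)$ occurs only once.
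Any other admissible $P\subset P'$ has relative rank $m+j$ with $j\geq1$.
Put $r'=r-2j$; the Borel subgroup corresponds to $r'=1$ or $r'=0$.
Put $\delta'=\delta/2^j$ if $r'>0$, and $\delta'=1$ if $r'=0$.
Then $D=\F_2[x_1,\dots,x_{m+j},h^{\delta'}]$.
The symmetric polynomials of positive degree in $x_1,\dots,x_{m+j}$ again lie in $J$.
(For $r'=0$ the root system has type $D_{m+j}$, and its last two operators coincide on polynomials in the $x_i$.)

Write $y_i=x_{m+i}$ for $1\leq i\leq j$ and $\Delta=\prod_{i<i'}(y_i+y_{i'})$.
The group $W'$ is $\mathfrak S_m\times(\Sigma\rtimes\mathfrak S_j)$.
Here $\Sigma$ consists of all sign changes of the $y_i$ if $r'>0$, and of the even ones if $r'=0$.
Modulo $2$, the group $\Sigma$ fixes all the $x_i$ and acts by $h\mapsto h+v$.
The element $v$ runs over the space $V$ of all sums of the $y_i$ if $r'>0$, and of the sums of even length if $r'=0$.

For $f\in D$, the sum $\sum_{\sigma\in\Sigma}\sigma f$ is divisible in $D$ by
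$$
\Theta=\prod_{0\neq v\in V}v^{\delta'}.
$$
Indeed, it suffices to take for $f$ a power of $h^{\delta'}$.
The sum is then a polynomial in $h^{\delta'}$ and the $y_i^{\delta'}$, and its terms cancel in pairs when one of the
linear forms $v^{\delta'}$ in these variables is set to zero.
The element $e$ of Lemma \ref{sum} is the product of $(y_1\cdots y_j)^{r'}\Delta^2$ and the Vandermonde determinant of
$x_1,\dots,x_m$.
That lemma therefore shows that
$$
\partial_{P'}(D)\subset\theta D,\quad\text{where }\theta=\frac{\Theta}{(y_1\cdots y_j)^{r'}\Delta}.
$$

By Moore's determinant formula, $\Theta$ is an alternant in $y_1,\dots,y_j$.
Its exponents are $\delta',2\delta',\dots,2^{j-1}\delta'$ if $r'>0$, and $0,1,2,4,\dots,2^{j-2}$ if $r'=0$.
In both cases all exponents are at least $r'$, and the largest is $\delta/2$.
So $\theta$ is a Schur polynomial whose partition has first part
$$
\delta/2-r'-(j-1)=\delta/2-r+j+1\geq m+j>m.
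$$
By the Jacobi--Trudi formula, such a Schur polynomial lies in the ideal generated by the symmetric polynomials of
positive degree in $x_1,\dots,x_{m+j}$.
Thus $\theta\in J$, and no shift of $U(E/P)$ occurs in $M(X_m)$.
\end{proof}

For instance, let $r=13$.
The motive of $X_m$ is indecomposable exactly for $m\leq20$, while $X_m$ is $2$-incompressible exactly for $m\leq51$.

\section{Exceptional groups}
\label{exc}

Let $G$ be absolutely simple of exceptional type, including ${}^3D_4$.
Let $Y=E/P'$ with $P'\neq G$, and let $P$ be the associated admissible subgroup.
The semisimple type of its Levi subgroup is the type of the anisotropic kernel of $G_E$ over a $p$-special closure of $F(Y)$.
If $G$ is split and this kernel is trivial, then $\cd_pY$ is given in \cite{Za}.
By \cite{Ti} and \cite{DG}, all other possibilities appear in the following table.
We take the relative root systems and the multiplicities from \cite{Ti}.

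\begin{thm}
\label{exceptional}
The canonical $p$-dimension of $Y$ is as follows.
$$
\begin{array}{c|c|c|c|c|c}
p&G&\text{kernel}&\Phi&\dim G/P&\cd_pY\\ \hline
2&F_4&B_3&BC_1&15&15\\
2&{}^1E_6&D_4&A_2&24&0\\
2&{}^2E_6&A_5&BC_1&21&21\\
2&{}^2E_6&D_4&BC_1&24&24\\
2&{}^2E_6&A_3&BC_2&30&30\\
2&{}^2E_6&\text{trivial}&F_4&36&17\\
2&E_7&D_6&BC_1&33&33\\
2&E_7&D_5+A_1&BC_1&42&42\\
2&E_7&D_4+A_1&BC_2&50&50\\
2&E_7\text{ simply connected}&D_4&C_3&51&26\\
2&E_7\text{ adjoint}&D_4&C_3&51&27\\
2&E_7&3A_1&F_4&60&45\\
2&E_8&E_7&BC_1&57&57\\
2&E_8&D_7&BC_1&78&78\\
2&E_8&D_6&BC_2&90&90\\
2&E_8&D_4&F_4&108&81\\ \hline
3&{}^3D_4&\text{trivial}&G_2&12&8\\
3&E_6&2A_2&G_2&30&20\\
3&E_7&E_6&A_1&27&0\\
3&E_8&E_6&G_2&84&56
\end{array}
$$
\end{thm}

\begin{proof}
We compute the top degree of $R=R(P)$ and apply Theorem \ref{main}(b).
A root space is a representation of $L$.
Together with Proposition \ref{formula}(b), this gives, for every simple root $\alpha$,
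\begin{equation}
\label{sandwich}
\delta(\alpha)\mid m_\alpha,\qquad
\delta(\chi)\geq d_\alpha\ \text{ whenever }\ p\nmid\langle\chi,\alpha^\vee\rangle.
\end{equation}

We also use the usual divided differences of type $A_2$ modulo $2$.
They act on $\F_2[u,v]=\F_2[x_1,x_2,x_3]/(x_1+x_2+x_3)$, where $u,v$ are the simple roots.
This ring is free over the ring of invariants, which is generated by
$$
q_2(u,v)=u^2+uv+v^2,\qquad q_3(u,v)=uv(u+v).
$$
The longest word sends $u^2v$ to $1$, and the six reduced words applied to $u^2v$ give a basis.
So, after any base change of the ring of invariants, the common kernel of the two operators is the new base ring.

\smallskip
{\em Types $BC_1$ and $BC_2$.}
We show that $R=\F_2$.
For $BC_1$ this is Proposition \ref{formula}(c).
For $BC_2$, let $\alpha,\beta$ be the simple roots, with $2\beta\in\Phi$.
Then $\partial_\beta=0$ and $\partial_\alpha^2=0$.
So $R\neq\F_2$ only if there is a $\chi$ with $\langle\chi,\alpha^\vee\rangle$ odd and $\delta(\chi)=d_\alpha$.
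For ${}^2E_6$ and $E_8$, the number $d_\alpha$ is $6$ and $12$, which are not powers of $2$.

For $E_7$ one has $d_\alpha=8$.
Here $G$ is adjoint: otherwise every $L$-torsor would come from $\operatorname{Spin}_8\times\operatorname{SL}_2$,
and $P$ would not be admissible.
So $\Lambda=\Z\alpha\oplus\Z\beta$, and $S$ is the center of $L$.
As representations of $\operatorname{Spin}_8\times\operatorname{SL}_2$, the root spaces of $\alpha$ and $\beta$ are
$8\otimes1$ and $8'\otimes2$, with two different $8$-dimensional representations.
If $\langle\chi,\alpha^\vee\rangle$ is odd, then the coefficient of $\beta$ in $\chi$ is odd.
So $\chi$ is non-trivial on the center of each factor, and $\delta(\chi)\geq16$.

\smallskip
{\em Types $A_1$ and $A_2$.}
For $A_1$ we have $d_\alpha=27$ and $\partial_\alpha(\alpha^{27})=2$.
For $A_2$ both multiplicities are $8$, and the longest word sends $\alpha_1^{16}\alpha_2^8$ to $1$.
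In both cases the top degree is $\dim G/P$.

\smallskip
{\em Type $G_2$.}
The lattice $\Lambda$ is the root lattice.
The long simple root $\alpha_1$ has multiplicity $1$.
The short one $\alpha_2$ has multiplicity $d=3,9,27$ for ${}^3D_4,E_6,E_8$.
By \eqref{sandwich}, $D=\F_3[\alpha_1,u]$ with $u=\alpha_2^d$.
We have
$$
\partial_1\alpha_1=2,\quad\partial_1u=-\alpha_1^{d-1},\quad\partial_2\alpha_1=0,\quad\partial_2u=2.
$$
So the ideal $(\alpha_1^2,u^2)$ is stable under both operators and lies in $J$.
As $\partial_1\partial_2(\alpha_1u)=1$, the top degree is $d+1$.

\smallskip
{\em Type $C_3$.}
The simple roots $\alpha_1,\alpha_2,\alpha_3$ have multiplicities $8,8,1$.
Let $\omega$ be the restriction to $S$ of the dominant generator of the character group of the Levi subgroup of type $E_6$.
Then $\delta(\omega)=1$, and $\omega$ is orthogonal to $\alpha_1^\vee$ and $\alpha_2^\vee$.
Put $\varepsilon=2$ for simply connected $G$ and $\varepsilon=1$ for adjoint $G$.
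One has
$$
\varepsilon\omega=2\alpha_1+4\alpha_2+3\alpha_3,\qquad\langle\omega,\alpha_3^\vee\rangle=2/\varepsilon.
$$
The elements $\alpha_1,\alpha_2,\omega$ form a basis of $\Lambda/2\Lambda$.
By \eqref{sandwich}, $D=\F_2[u,v,\omega]$ with $u=\alpha_1^8$ and $v=\alpha_2^8$.
We have $\partial_3u=0$ and $\partial_3v=\alpha_3^7=(\varepsilon\omega)^7$.
So the ideal generated by $q_2(u,v)$, $q_3(u,v)$, and $\omega^\varepsilon$ lies in $J$.
The word $\partial_3^{\varepsilon-1}\partial_1\partial_2\partial_1$ sends $u^2v\omega^{\varepsilon-1}$ to $1$.
Hence the top degree is $23+\varepsilon$.

\smallskip
{\em Type $F_4$.}
Again $\Lambda$ is the root lattice.
The long simple roots $\alpha_1,\alpha_2$ have multiplicity $1$.
The short ones $\alpha_3,\alpha_4$ have multiplicity $d=2,4,8$ for ${}^2E_6,E_7,E_8$.
By \eqref{sandwich}, $D=\F_2[\alpha_1,\alpha_2,u,v]$ with $u=\alpha_3^d$ and $v=\alpha_4^d$.
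The non-zero values of the operators on the generators are
$$
\partial_1\alpha_2=\partial_2\alpha_1=\partial_3v=\partial_4u=1,\qquad\partial_2u=\alpha_2^{d-1}.
$$
Put $\varepsilon=2$ if $d=2$ and $\varepsilon=1$ otherwise.
Write $q_i=q_i(u,v)$ and let
$$
I=\big(q_2(\alpha_1,\alpha_2),\;q_3(\alpha_1,\alpha_2),\;q_2^\varepsilon,\;q_3^\varepsilon\big).
$$
This ideal contains $\alpha_2^3$, and therefore contains $\partial_2(u^\varepsilon)=\alpha_2^{d\varepsilon-1}$.
So $I$ is stable under all four operators, and $I\subset J$.

To prove that $I=J$, it suffices to show that only constants are killed by all four operators on $D/I$.
Indeed, a non-zero homogeneous element of $J/I$ of least degree would be killed by all of them.
Let $C$ be the image of $\F_2[\alpha_1,\alpha_2]$ in $D/I$.
The common kernel of $\partial_1,\partial_2$ on $C$ is $\F_2$.
If $\varepsilon=1$, the common kernel of $\partial_3,\partial_4$ is $C$, and we are done.

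If $\varepsilon=2$, the common kernel of $\partial_3,\partial_4$ consists of the elements
$$
f=c_0+c_1q_2+c_2q_3+c_3q_2q_3,\qquad c_i\in C.
$$
The operator $\partial_1$ is $\F_2[u,v]$-linear, and modulo $I$ one has
$$
\partial_2q_2=\alpha_2v,\qquad\partial_2q_3=\alpha_2v^2,\qquad\partial_2(q_2q_3)=\alpha_2v^4.
$$
The elements $1,q_2,q_3,q_2q_3,v,v^2,v^4$ are linearly independent over $C$.
So the equations $\partial_1f=\partial_2f=0$ force first that all $c_i$ are constants, and then that $c_1=c_2=c_3=0$.

Thus $R=D/I$ in all three cases.
Its top degree is $3+(5\varepsilon-2)d$, that is, $19$, $15$, and $27$.
\end{proof}

\begin{rem}
The two rows with trivial kernel concern Borel subgroups of non-split groups, which are studied modulo norms in
\cite{GZ} and \cite{AG}.
For example, the value $17=3+5+9$ agrees with the maximal $J$-invariant of type ${}^2E_6$ found in \cite{GZ}.
\end{rem}

\end{document}
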